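\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent{#1.}\ \emph{#2}}

\title{Absence of many-body localization for interacting fermions\\ on tree graphs at strong disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on regular trees of large branching number $K$ a nearest-neighbor interaction destroys Anderson localization at positive particle density. Without the interaction all states are localized once the disorder exceeds order $K\log K$. With it, the infinite-temperature dynamics has purely absolutely continuous spectrum, apart from the constants, up to disorder of order $K^{7/6}$, and this holds for every realization of the potential. In particular the system is mixing and has no quasi-local integral of motion. With a longer but finite range, an arbitrarily weak fixed interaction has the same effect when the disorder is any given power of $K$.
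\end{abstract}

\section{Introduction}

Whether Anderson localization \cite{A} survives an interaction between the particles is one of the oldest questions about it \cite{FA}. The accepted answer \cite{AGKL,GMP,BAA} is that at positive density a short-range interaction can make the system its own heat bath. It then relaxes, even though every one-particle state is localized. To our knowledge this has not been proved for any lattice Hamiltonian.

For a single particle on a tree graph, Aizenman and Warzel showed that states which look localized are joined into extended ones by resonances. These are enabled by fluctuations, and they are made abundant by the exponential growth of the volume \cite{AW1,AW2}. The letter \cite{AW1} ends with two problems. The first, to show that bounded potentials produce no localization at weak disorder, has been settled by Drogin and Smart \cite{DS}. The second asks whether such resonances play a comparable role for particles with short-range interactions.

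Our purpose is to address the second problem. We add a density--density interaction to the fermionic Hamiltonian of \cite{AW1}, and prove complete many-body delocalization in a regime where the free particles are completely localized.

The resonances involved here are between neighboring sites, and the fluctuations which enable them are those of the surrounding particles. Heuristically, the interaction energy brings a small fraction of the bonds into resonance. A density fluctuation thereby acquires a small amplitude to become a current. The frequency of that current depends on the occupation of many other sites, so it generates density fluctuations at all of them. On a tree almost all of these sites are new, and the process can be supercritical. We turn this picture into a positive commutator estimate on the space of observables, which controls the dynamics at all times.

\section{The basic model}

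Let $\T$ be the Bethe lattice of degree $K+1$, and let $a_v^*,a_v$ be fermionic creation and annihilation operators, with $n_v=a_v^*a_v$. We consider
\begin{equation}\label{eq:H}
H\ =\ t\sum_{e}T_e+\sum_{v}\varepsilon_v n_v+U\!\!\sum_{\{v,w\}:\,1\le \dist(v,w)\le r}\!\! n_vn_w ,
\qquad T_{\{v,w\}}=a_v^*a_w+a_w^*a_v .
\end{equation}
The first sum is over the edges, $t\neq0$, and $\varepsilon_v\in[-W/2,W/2]$. The \emph{Anderson potential} is the case of independent, uniformly distributed $\varepsilon_v$. The main example is $r=1$. For $U=0$ this is the model of \cite{AW1}.

Fix a density $\rho\in(0,1)$. Let $\omega$ be the infinite-temperature state of that density, in which each site is occupied independently with probability $\rho$. Let $\cD$ be the space of \emph{local observables}, i.e.\ of polynomials in the $a_v,a_v^*$. Its completion in the scalar product $\av{O,Y}=\omega(O^*Y)$ is denoted by $\cH$. This space contains all norm limits of local observables, however slowly their tails decay.

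The Liouvillian $LO=[H,O]$ maps $\cD$ into itself, and by Lemma~\ref{lem:ext} below it is essentially self-adjoint there. For finite $\Lambda\subset\T$ the restriction $H_\Lambda$ conserves the particle number, so $[H_\Lambda,\cdot\,]$ is bounded and self-adjoint on $\cH$. These operators converge to $L$ on the core $\cD$. Hence \cite[Thms.~VIII.21, VIII.25]{RS}
\begin{equation}\label{eq:dyn}
O(\tau)\ :=\ e^{i\tau L}O\ =\ \lim_{\Lambda\uparrow\T}e^{i\tau H_\Lambda}Oe^{-i\tau H_\Lambda}\qquad\text{in }\cH .
\end{equation}

Put
\[
\sigma=\sqrt{\rho(1-\rho)},\qquad \nu_v=(n_v-\rho)/\sigma,\qquad \kappa=(1-2\rho)/\sigma ,
\]
so that $\nu_v^2=1+\kappa\nu_v$. An orthonormal basis of $\cH$ is formed by the finite ordered products which have at each site one of the factors
\[
1,\qquad \nu_v,\qquad a_v/\sqrt\rho,\qquad a_v^*/\sqrt{1-\rho}.
\]
We use the following operators on $\cH$.
\begin{itemize}
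\item The projections $o_v$, $z_v$ and $x_v$ select the products whose factor at $v$ is, respectively, $1$, $\nu_v$, or one of the last two. In the last case we call $v$ \emph{odd}. We set $q_v=1-o_v$, and $q_e=1-o_vo_w$ for an edge $e=\{v,w\}$.
\item The map $d_v$ replaces the factor $\nu_v$ by $1$ and annihilates all other products. Thus $d_v^*d_v=z_v$ and $d_vd_v^*=o_v$.
\item The map $s_v=[n_v,\cdot\,]$ is self-adjoint, with $s_v^2=x_v$ and $s_vd_v=d_vs_v=0$.
\item The map $X_vO=\frac12(\nu_vO+O\nu_v)$ is given by $X_v=d_v+d_v^*+\kappa(z_v+\frac12x_v)$.
\item The map $\ell_e=[T_e,\cdot\,]$ is self-adjoint, with $\|\ell_e\|\le2$ and $\ell_e=q_e\ell_eq_e$. It commutes with $s_v+s_w$, and it reverses the parity of both ends of $e$, i.e.\ $\ell_ex_v=(1-x_v)\ell_e$ for $v\in e$.
\end{itemize}
An operator on $\cH$ is \emph{localized} in a finite set $\Lambda$ if it lies in the unital $*$-algebra generated by the $s_v,d_v,\ell_e$ with $v\in\Lambda$ and $e\subset\Lambda$. Since $\nu_v$ and $T_e$ are even, operators localized in disjoint sets commute.

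Write $B_v=\{w:1\le\dist(v,w)\le r\}$. From $[n_vn_w,\cdot\,]=s_v(\rho+\sigma X_w)+s_w(\rho+\sigma X_v)$ we get
\begin{equation}\label{eq:L}
L\ =\ t\sum_e\ell_e+\sum_vs_v\Big(\varepsilon_v+U\sum_{w\in B_v}(\rho+\sigma X_w)\Big).
\end{equation}

\section{The phase diagram}

For $U=0$ much is known. Absolutely continuous (\emph{ac}) spectrum is present at weak disorder \cite{Kl,AW2,DS}. For large $K$ the transition occurs at $W/|t|$ of order $K\log K$, as predicted in \cite{AAT} and established, for suitable classes of distributions, in \cite{Ba,AL}.

We shall need only the localized side. For the Anderson potential the fractional moment method \cite{AM} gives
\[
\mathbb E\,|t\,G(v,w;z)|^s\ \le\ \Big[\frac{(2|t|/W)^s}{1-s}\Big]^{\dist(v,w)+1},\qquad 0<s<1 ,
\]
where $G$ is the one-particle Green function. (One factorizes $G$ along the path and integrates over one site at a time.) Take $s=1-1/\log K$. The bound is then summable in $w$ if $K$ is large and
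\begin{equation}\label{eq:loc}
W\ \ge\ 6\,|t|\,K\log K .
\end{equation}
By the Simon--Wolff criterion \cite{SW} there is then almost surely an orthonormal basis of one-particle eigenfunctions $f_k$. The occupation numbers $a^*(f_k)a(f_k)$ form a complete set of integrals of motion. The monomials in the $a^*(f_k),a(f_k)$ are eigenvectors of $L$ which span $\cH$, so that $L$ has pure point spectrum.

For $U\ne0$ two regimes are expected \cite{GMP,BAA}:
\begin{enumerate}[i.]
\item a many-body localized one, in which dressed versions of these integrals of motion persist;
\item a thermal one, in which none survive and all correlations decay.
\end{enumerate}
Rigorous work has mostly concerned the first; see \cite{Hu} for an introduction. On $\mathbb Z^d$ localization is known for a fixed number of particles \cite{AW3,CS}. For spin chains there is Imbrie's proof under an assumption on the level statistics \cite{I}, and a proof of the absence of normal heat conduction \cite{DGHP}. Beyond one dimension the first regime has been argued to be unstable \cite{DH}.

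Proofs of relaxation are available for small systems coupled to a free reservoir \cite{JP,Me} and for local perturbations of the free Fermi gas \cite{BM}. In those cases the continuous spectrum is there before the interaction is switched on. Mixing is also known for special discrete-time circuits \cite{BKP}. Our result places the Hamiltonian \eqref{eq:H} in regime ii.\ for a range of parameters within \eqref{eq:loc}.

\section{Our main result}

The relevant quantity is the \emph{size} of an observable \cite{RSS,BGL}. It is measured by the first of the operators
\[
\cN=\sum_vq_v,\qquad \cX=\sum_vx_v ,
\]
while the second counts only the odd sites. The kernel of $\cN$ is spanned by the identity observable $\one$. On $\one^\perp$ we have $\cN\ge1$.

\medskip
\noindent{\bf Definition}\ {\it An operator on $\cD$ is called \emph{extensive} if it has the form $\sum_vM_v$, where $\sup_v\|M_v\|<\infty$, each $M_v$ is localized in a ball $\Lambda_v$ of fixed radius around $v$, and both $M_v$ and $M_v^*$ vanish on the range of $\prod_{w\in\Lambda_v}o_w$.}
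\medskip

By \eqref{eq:L} the Liouvillian is extensive. We start from the following criterion for delocalization.

\begin{theorem}\label{thm:crit}
Suppose that there are a symmetric extensive operator $A$ and a number $g>0$ such that
\begin{equation}\label{eq:mourre}
i[L,A]\ \ge\ g\,\cN\qquad\text{on }\cD .
\end{equation}
Then $L$ has purely ac spectrum on $\one^\perp$. Moreover, there are $C,\lambda>0$ such that for every local $O\neq0$ with $\omega(O)=0$, and all $Y\in\cH$,
\begin{equation}\label{eq:decay}
\int_{-\infty}^\infty|\av{O,Y(\tau)}|^2\,d\tau\le C\,\|\cN O\|^2\|Y\|^2,
\qquad
\liminf_{|\tau|\to\infty}e^{-\lambda|\tau|}\av{O(\tau),\cN O(\tau)}>0 .
\end{equation}
\end{theorem}

The use of positive commutators goes back to Putnam, Kato and Mourre \cite{P,Ka,Mo}, and our passage to a bounded function of $A$ is in the spirit of \cite{Ge}. The method has been applied to one particle on a tree \cite{AF} and to Liouvillians with free reservoirs \cite{Me}. The conclusion rules out the usual signatures of many-body localization.

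\begin{corollary}\label{cor:therm}
Under the assumption of Theorem~\ref{thm:crit}:
\begin{enumerate}[i.]
\item The only integrals of motion in $\cH$ are the multiples of $\one$.
\item The dynamics is mixing: $\omega(O\,Y(\tau))\to\omega(O)\omega(Y)$ as $|\tau|\to\infty$, for all local $O$ and $Y$.
\item Typical eigenstates are thermal. Let $(\Psi_k)$ be any orthonormal basis of joint eigenvectors of $H_\Lambda$ and the particle number, with $N_k$ particles in $\Psi_k$. Then for every local $O$
\[
\lim_{\Lambda\uparrow\T}\ \sum_k\rho^{N_k}(1-\rho)^{|\Lambda|-N_k}\,\big|\av{\Psi_k,O\Psi_k}-\omega(O)\big|^2\ =\ 0 .
\]
\end{enumerate}
\end{corollary}

The main step is to show that the criterion is met.

\begin{theorem}\label{thm:main}
For every integer $r\ge1$ and every $\rho\in(0,1)$ there are $K_0,C_0,c_0\in(0,\infty)$ with the following property. If $K\ge K_0$ and
\begin{equation}\label{eq:regime}
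C_0\,K^{(1-r)/2}\ \le\ \frac{|U|}{|t|}\ \le\ c_0\,K^{2/3},\qquad W\ \le\ K^{r/2}\,|U| ,
\end{equation}
then the assumption of Theorem~\ref{thm:crit} holds for every potential with values in $[-W/2,W/2]$.
\end{theorem}

No realization of the potential is excluded, so the result covers the arbitrarily large atypical regions which an infinite random sample contains. Comparing \eqref{eq:regime} with \eqref{eq:loc}, we reach our main conclusion.

\begin{corollary}\label{cor:main}
Consider the Anderson potential, with $t=1$ and $\rho\in(0,1)$, in either of the following cases.
\begin{enumerate}[i.]
\item The interaction is between nearest neighbors, and
\[
6K\log K\le W\le c_0K^{7/6},\qquad W/\sqrt K\le|U|\le c_0K^{2/3}.
\]
\item The numbers $U\neq0$, $p>1$ and $r>2p$ are fixed, and $6K\log K\le W\le K^p$.
\end{enumerate}
Then for all sufficiently large $K$ the Liouvillian of the non-interacting system almost surely has pure point spectrum, whereas that of the interacting system has purely ac spectrum on $\one^\perp$. The interacting system satisfies \eqref{eq:decay} and all the conclusions of Corollary~\ref{cor:therm}.
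\end{corollary}

\section{Proof of Theorem 1}

Let $\cH_k$ be the domain of $(\cN+1)^k$, with norm $\|Y\|_k=\|(\cN+1)^kY\|$. We use only $0\le k\le4$. The space $\cD$ is dense in each $\cH_k$. In this section constants may depend on all the parameters and on $A$.

\begin{lemma}\label{lem:ext}
An extensive operator $M$ maps $\cD$ into $\cD$ and satisfies
\begin{equation}\label{eq:form}
|\av{Y,MY'}|\le C\|\cN^{1/2}Y\|\,\|\cN^{1/2}Y'\|,\qquad \|MY\|_k\le C\|Y\|_{k+1}.
\end{equation}
Commutators of extensive operators are extensive. If $M$ is symmetric, it is essentially self-adjoint on $\cD$, and $\|e^{i\tau M}Y\|_k\le e^{C|\tau|}\|Y\|_k$.
\end{lemma}

\begin{proof}
We have $M_v=\Pi_vM_v\Pi_v$, where $\Pi_v=1-\prod_{w\in\Lambda_v}o_w$ and $\sum_v\Pi_v\le C\cN$. This gives the invariance of $\cD$ and the first bound. Hence the block of $M$ between the eigenspaces $\cN=n$ and $\cN=n'$ has norm at most $C\sqrt{nn'}$. It vanishes unless $|n-n'|\le C$, and the second bound follows. The claim on commutators holds because terms with disjoint balls commute.

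The block bounds give $\|M^jY\|\le C_Y^j\,j!$ for $Y\in\cD$ and $j\ge1$. So Nelson's analytic vector theorem \cite[Thm.~X.39]{RS} yields essential self-adjointness. For $f=\min(\cN+1,m)^{2k}$ the same block bounds give $|\av{Y,[M,f]Y}|\le C\av{Y,fY}$, uniformly in $m\ge1$. As $f$ is bounded, this extends as a form inequality to the domain of the closure of $M$. Apply Gronwall's inequality and let $m\to\infty$.
\end{proof}

We now work in $\one^\perp$, which reduces $L$ and $A$. Set $M=i[L,A]$. By \eqref{eq:mourre},
\[
\av{Y,MY}\ \ge\ \tfrac g2\,\|Y\|_{1/2}^2 .
\]
Let $G_y=(A-iy)^{-1}$. By the lemma, if $R$ is large then $G_y$ has norm at most $2/|y|$ on each $\cH_k$ for $|y|\ge R$. The resolvent identity gives
\begin{equation}\label{eq:res}
\|G_{\pm y}Y\|_{1/2}\ \le\ 5\,\|G_RY\|_{1/2}\qquad(y\ge R).
\end{equation}
The constants in the next two paragraphs do not depend on $R$.

Consider the bounded operator
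\[
F=\arctan(A/R)=\tfrac12\int_R^\infty(G_y+G_{-y})\,dy ,
\]
where the integral converges on the domain of $A$. On $\cH_4$, where all the following products are defined,
\[
i[L,G_y]\ =\ -G_yMG_y\ =\ -\tfrac12\big(G_y^2M+MG_y^2\big)+\tfrac12\,G_y^2\,[A,[A,M]]\,G_y^2 .
\]
By \eqref{eq:form} and \eqref{eq:res}, the expectation of the last term in $Y$ is at most $Cy^{-2}\|G_RY\|_{1/2}^2$ in modulus. For the other terms we use $-\frac12\int_R^\infty(G_y^2+G_{-y}^2)\,dy=R\,G_R^*G_R$. Thus, in the sense of forms,
\[
\av{Y,i[L,F]Y}\ \ge\ R\,\Re\av{G_RY,G_RMY}-CR^{-1}\|G_RY\|_{1/2}^2 .
\]

Since $G_RM=MG_R-G_R[A,M]G_R$, the right side is at least $(\frac12gR-C)\|G_RY\|_{1/2}^2$. We fix $R$ so large that $\frac12gR-C\ge1$.

The group $e^{-i\tau L}$ preserves $\cH_4$, and $\|F\|\le\pi/2$. Integrating the derivative of the expectation of $F$ along an orbit, we obtain
\[
\int_{-\infty}^\infty\|G_R\,e^{-i\tau L}Y\|^2\,d\tau\ \le\ \pi\|Y\|^2 .
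\]
By Fatou's lemma this extends to all $Y\in\one^\perp$. The first bound in \eqref{eq:decay} follows from $\av{O,Y(\tau)}=\av{(A+iR)O,G_RY(\tau)}$ and \eqref{eq:form}. For $Y=O$ it says that the spectral measure of $O$ has a square integrable Fourier transform, so this measure is \emph{ac}. Such $O$ are dense in $\one^\perp$, which proves the spectral statement.

Finally, let $a(\tau)=\av{O(-\tau),AO(-\tau)}$. By \eqref{eq:mourre} and \eqref{eq:form},
\[
a'(\tau)\ \ge\ g\,\av{O(-\tau),\cN O(-\tau)}\ \ge\ g\max\{\|O\|^2,\ |a(\tau)|/C\}.
\]
So $|a|$ grows exponentially in both time directions, and with it the size. \qed

\begin{proof}[Proof of Corollary~\ref{cor:therm}]
Part i.\ is immediate, and ii.\ is the Riemann--Lebesgue lemma. For iii.\ we may assume $\omega(O)=0$. The numbers $\av{\Psi_k,O\Psi_k}$ are unchanged if $O$ is replaced by its average $\overline O$ over the finite-volume evolution during $[0,T]$. Hence the sum is at most $\omega(\overline O^*\overline O)$. By \eqref{eq:dyn} this converges to $\|T^{-1}\int_0^TO(\tau)\,d\tau\|^2$, which tends to zero as $T\to\infty$.
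\end{proof}

\section{Proof of Theorem 2}

From now on $C$ and $c_1,c_2$ denote positive constants which depend only on $r$ and $\rho$. We fix $Y\in\cD$ and write $\av M=\av{Y,MY}$.

\step{1}{Geometry and parameters.}
Orient $\T$ by choosing one of its ends. Every site $c$ then has a generation in $\mathbb Z$, one parent $c^-$, and $K$ children. We label each edge by its lower end, $e_c=\{c^-,c\}$. Put
\[
D=K^r,\qquad u=D^{-1/2}.
\]
Let $\hat w$ be the $r$-th ancestor of $w$, and let $S_v=\{w:\hat w=v\}$. The sets $S_v$ have $D$ elements each, and they partition $\T$. With $J(v,w)=1[w\in B_v]$ we have
\begin{equation}\label{eq:geom}
|B_v\setminus S_v|\le\frac{2D}{K-1},\qquad \|uJ\|_{\ell^2\to\ell^2}\le(r+1)^2 .
\end{equation}
The first bound holds because $|B_v|=(K+1)(D-1)/(K-1)$. The second is the Schur test with weight $K^{-n/2}$ on generation $n$. Indeed, the sites reached by $i$ steps up and then $j$ steps down contribute at most $K^{(i+j)/2}$.

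Dividing $H$ by $\sigma U\sqrt D$ does not affect the claim. Neither does the substitution $a_v\to-a_v$ on every other generation, which reverses the sign of the hopping. We may thus assume that $L=L_0+L_1$, with
\[
L_0=\sum_vs_v\Big(h_v+u\sum_{w\in B_v}X_w\Big),\qquad
L_1=\frac{\theta}{\sqrt K}\sum_c\ell_c,\qquad
\theta=\frac{u\sqrt K\,|t|}{\sigma|U|}.
\]
Here $\ell_c=\ell_{e_c}$, and $|h_v-h_w|\le1/\sigma$ by \eqref{eq:regime}. All the operators $s_v$ and $X_w$ commute with each other. We write $m_w=\sum_{v\in B_w}s_v$.

Let $\eta>0$ be small, depending only on $r$ and $\rho$. We shall call a bond resonant if its detuning is of order $\delta:=\eta\min\{1,\theta^2/u^2\}$. If $C_0=\sigma^{-1}\eta^{-3}$, $c_0=\eta$ and $K_0$ is large, then
\begin{equation}\label{eq:par}
\delta\le\eta,\qquad \delta u^2\le\eta\theta^2,\qquad u\le K^{-1/2}\le\eta\delta,\qquad \theta\le\eta\delta^2 .
\end{equation}
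The first two relations hold by definition. By \eqref{eq:regime} we have $\theta^2/u^2\ge\eta^{-2}K^{-1/3}$. Hence $\delta\ge\eta^{-1}K^{-1/3}$ for large $K$, which gives the third. If $\delta=\eta$, the fourth follows from $\theta\le(\sigma C_0)^{-1}=\eta^3$. Otherwise $\theta^2=\delta u^2/\eta\le\delta/(\eta K)\le\eta^2\delta^4$.

\step{2}{The conjugate operator.}
It has one part for each of the two processes described in the introduction. The first part is
\[
A_1=u\sum_ws_{\hat w}P_w,\qquad P_w=i(d_w-d_w^*).
\]
For the second, consider an edge $e_c$, and write $v=c^-$. Let $S_c'\subset B_v$ be the set of the $D$ sites at distance $r$ from $v$ and $r+1$ from $c$. The detuning of the edge is
\begin{equation}\label{eq:E}
\begin{aligned}
E_c&=h_v-h_c+u\sum_{w\in B_v\setminus e_c}X_w-u\sum_{w\in B_c\setminus e_c}X_w\\
&=h_v-h_c+u\sum_{w\in S_c'}X_w-u\sum_{w\in S_c}X_w .
\end{aligned}
\end{equation}
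Set
\[
\phi(y)=\frac{\delta^2}{\delta^2+y^2},\qquad \phi_c=\phi(E_c),\qquad p_c=z_vo_c,\qquad j_c=\ell_cp_c .
\]
The operator $\phi_c$ commutes with $L_0$, with all $s_w$, and with everything localized in $e_c$. The operator $j_c$ turns a density fluctuation at $v$ into a current along $e_c$, and $j_c=x_vx_cj_cp_c$. Define
\[
A_2=\frac{i}{\sqrt K}\sum_c\phi_c(j_c^*-j_c),\qquad \cR=\frac1K\sum_c\phi_cp_c .
\]
Both $A_1$ and $A_2$ are symmetric and extensive. We shall take $A=A_1+\beta A_2$, and prove that
\begin{align}
\av{i[L_0,A_1]}&\ge(1-C/K)\av\cX-Cu^2\av\cN,\label{eq:01}\\
\av{i[L_1,A_1]}&\ge-C\theta\sqrt{\av\cX\av\cN},\label{eq:11}\\
\av{i[L_0,A_2]}&\ge-C\delta\sqrt{\av\cX\av\cR}-C\av\cX,\label{eq:02}\\
\av{i[L_1,A_2]}&\ge2\theta\av\cR-\frac{4\theta}K\av\cN-C\theta\sqrt{\av\cX\av\cN}
-\frac{C\theta}{\delta}\Big(\av\cX+\sqrt{\av\cX\av\cR}\Big),\label{eq:12}\\
\av\cR&\ge(c_1\delta-2/K)\av\cN-\av\cX.\label{eq:R}
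\end{align}

One elementary bound will be used twice. If $b=u\sum_{w\in S}d_w$ and $|S|\le D$, then $[b,b^*]\le1$. Therefore, for every vector $\Phi$,
\begin{equation}\label{eq:field}
\|(b\pm b^*)\Phi\|^2\le4\|b\Phi\|^2+2\|\Phi\|^2,\qquad
\|b\Phi\|^2\le\Big(u\sum_{w\in S}\|z_w\Phi\|\Big)^2\le\sum_{w\in S}\|z_w\Phi\|^2 .
\end{equation}

\step{3}{Proof of \eqref{eq:01} and \eqref{eq:11}.}
A computation at a single site gives
\[
\Gamma_w:=i[X_w,P_w]=2(o_w-z_w)+\kappa(d_w+d_w^*)\ \ge\ 1-(3+\kappa^2)q_w .
\]
Since the operators $s_v$ commute with all $X_w$ and $P_w$,
\[
i[L_0,A_1]=u^2\sum_wx_{\hat w}\Gamma_w+u^2\sum_v\ \sum_{w\in B_v\setminus S_v}s_vs_{\hat w}\Gamma_w .
\]
The first sum is at least $\cX-Cu^2\cN$. Each term of the second is bounded below by $-Cu^2x_v$. With \eqref{eq:geom} this proves \eqref{eq:01}.

Next, $\ell_c=x_c\ell_c+(x_c\ell_c)^*$, and $A_1$ commutes with $x_c$. By the Cauchy--Schwarz inequality,
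\[
|\av{i[L_1,A_1]}|\ \le\ \frac{2\theta}{\sqrt K}\,\av\cX^{1/2}\Big(\sum_e\|[\ell_e,A_1]Y\|^2\Big)^{1/2}.
\]
Here
\[
[\ell_e,A_1]=\sum_{v\in e}[\ell_e,s_v]\Big(u\sum_{w\in S_v\setminus e}P_w\Big)q_e+u\sum_{w\in e}[\ell_e,s_{\hat w}P_w].
\]
The last commutator vanishes on the vectors annihilated by both $x_{\hat w}$ and $q_e$. Hence, by \eqref{eq:field},
\[
\|[\ell_e,A_1]Y\|^2\ \le\ C\,\Big\langle q_e+\sum_{v\in e}\sum_{w\in S_v}z_w+u^2\sum_{w\in e}x_{\hat w}\Big\rangle .
\]
Each of the three terms in the bracket sums over $e$ to at most $(K+1)\cN$. This proves \eqref{eq:11}.

\step{4}{Proof of \eqref{eq:02}.}
Let $v=c^-$. We have $j_cs_v=j_cs_c=0$. On the range of $j_c$ we have $s_c=-s_v$ and $X_v=X_c=\kappa/2$. It follows that
\[
[L_0,j_c]=s_vE_cj_c+u[X_v,j_c]\,m_v+u[X_c,j_c]\,m_c ,
\]
and the range of each term lies in that of $x_c$. Also
\[
\av{i[L_0,A_2]}=2K^{-1/2}\,\Re\sum_c\av{\phi_c[L_0,j_c]}.
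\]
Since $|y|\phi(y)\le\delta\phi(y)^{1/2}$, the modulus of this quantity is at most
\[
\frac C{\sqrt K}\sum_c\|x_cY\|\Big(\delta\|\phi_c^{1/2}p_cY\|+u\|m_{c^-}Y\|+u\|m_cY\|\Big).
\]
By \eqref{eq:geom}, $u^2\sum_wm_w^2\le C\cX$. So \eqref{eq:02} follows from the Cauchy--Schwarz inequality.

\step{5}{A bound on processes involving two edges.}
For a finite set $S\subset\T$ let $Y_S$ be the component of $Y$ in which the set of odd sites is exactly $S$.

\begin{lemma}\label{lem:pair}
Let $k(c,b)\ge0$ be a bounded matrix on $\ell^2(\T)$ with finitely many nonzero entries in each row. Let $M_{cb}$ be operators of norm at most $k(c,b)$ which change the set of odd sites from $S$ to $S\triangle e_b\triangle e_c$. Let $Q_c$ be contractions which commute with all $x_w$. Then
\[
\Big|\sum_{c,b}\av{x_cM_{cb}Q_c}\Big|^2\ \le\ C\av\cX\Big(\|k\|^2\av\cX+\Big[\sup_c\sum_bk(c,b)^2\Big]\sum_c\|Q_cY\|^2\Big).
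\]
\end{lemma}

\begin{proof}
Splitting the sum in two, we may assume that the generations of all the sites $b$ have the same parity. By the Cauchy--Schwarz inequality it suffices to bound $\sum_c\|\sum_bM_{cb}Q_cY\|^2$.

Put $\psi(S)=\|Y_S\|$ and $\psi_c(S)=\|Q_cY_S\|\le\psi(S)$. On square summable functions of $S$ define
\[
(\alpha_bf)(S)=1[b\notin S]\,f(S\triangle e_b),\qquad \gamma_c=\sum_bk(c,b)\,\alpha_b .
\]
Then $((\alpha_b+\alpha_b^*)f)(S)=f(S\triangle e_b)$. The triangle inequality in each sector gives
\[
\Big\|\sum_bM_{cb}Q_cY\Big\|\ \le\ \|(\gamma_c+\gamma_c^*)\psi_c\| .
\]
For distinct $b,b'$ of the chosen parity we have $b\notin e_{b'}$ and $b'\notin e_b$, so $[\alpha_b,\alpha_{b'}^*]=0$. Hence $[\gamma_c,\gamma_c^*]\le\sum_bk(c,b)^2$, and
\[
\|(\gamma_c+\gamma_c^*)\psi_c\|^2\ \le\ 4\|\gamma_c\psi_c\|^2+2\|Q_cY\|^2\sum_bk(c,b)^2 .
\]
Finally, $\|\gamma_c\psi_c\|\le\sum_bk(c,b)\|\alpha_b\psi\|=\sum_bk(c,b)\|x_bY\|$. The squares of these numbers sum over $c$ to at most $\|k\|^2\av\cX$.
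\end{proof}

\step{6}{Proof of \eqref{eq:12}.}
We have
\begin{equation}\label{eq:sum}
\av{i[L_1,A_2]}=\frac{\theta}{K}\sum_{c,b}2\Re\av{[\ell_b,\phi_cj_c]}.
\end{equation}
We again write $v=c^-$, and distinguish three cases.

\emph{i. Equal edges.} One computes $\ell_c\nu_v=(a_c^*a_v-a_v^*a_c)/\sigma$ and $\ell_c^2\nu_v=2(\nu_v-\nu_c)$. Thus
\[
\ell_c^2p_c=2p_c-2d_c^*d_v,\qquad j_c^*j_c=2p_c,\qquad j_cj_c^*\le2x_c .
\]
Since $d_c^*d_v+d_v^*d_c\le p_c+z_c$, we get
\[
[\ell_c,j_c]+[\ell_c,j_c]^*=\ell_c^2p_c+p_c\ell_c^2-2j_cj_c^*\ \ge\ 2p_c-4q_c .
\]
Both sides commute with $\phi_c$, and $0\le\phi_c\le1$. So the terms $b=c$ contribute at least $2\theta\av\cR-4\theta\av\cN/K$.

\emph{ii. Disjoint edges.} In this case $[\ell_b,\phi_cj_c]=j_c[\ell_b,\phi_c]=x_cM_{cb}Q_c$, with
\[
M_{cb}=j_c[\ell_b,\phi_c]\,\phi_c^{-1/2},\qquad Q_c=\phi_c^{1/2}p_c .
\]
This vanishes unless $e_b$ meets $B_v\cup B_c$, which leaves at most $CKD$ choices of $b$ for each $c$.

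Let $E'$ be obtained from $E_c$ by omitting the sites of $e_b$. It commutes with $E_c$ and with $\ell_b$, and $\|E_c-E'\|\le Cu$. As $|(\log\phi)'|\le1/\delta$, we have $\phi_c=(1+\xi)\phi(E')$ with $\|\xi\|\le Cu/\delta\le\frac12$. Hence $[\ell_b,\phi_c]=[\ell_b,\xi]\phi(E')$, and $\|M_{cb}\|\le Cu/\delta$.

Take $k(c,b)=Cu/\delta$ for the pairs that occur, and $k(c,b)=0$ otherwise. Then $\sum_bk(c,b)^2\le CK/\delta^2$. Entry by entry, $k\le C\delta^{-1}I^{\mathsf T}(uJ)I$, where $I$ is the site--edge incidence matrix. Since $\|I\|^2\le2(K+1)$, this gives $\|k\|\le CK/\delta$. Also $\sum_c\|Q_cY\|^2=K\av\cR$. By Lemma~\ref{lem:pair}, these terms contribute to \eqref{eq:sum} at most
\[
C\theta\delta^{-1}\Big(\av\cX+\sqrt{\av\cX\av\cR}\Big)
\]
in modulus.

\emph{iii. Adjacent edges.} We treat the products $\ell_b\phi_cj_c$ and $\phi_cj_c\ell_b$ separately. Both are unchanged by a factor $q_{e_c}$ on the right. For the second one this is because $j_c$ requires the common site not to be odd, so that site must be odd before $\ell_b$ acts. Both products are also unchanged by a factor $x_c$ on the left, except for $\ell_b\phi_cj_c$ when $b$ is a child of $c$.

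Apart from this exception, Lemma~\ref{lem:pair} applies with $Q_c=q_{e_c}$, and with $k(c,b)=C$ for the $2K$ edges $e_b$ adjacent to $e_c$. We then have
\[
\|k\|\le CK,\qquad \sum_bk(c,b)^2\le CK,\qquad \sum_c\|Q_cY\|^2\le(K+1)\av\cN .
\]
So the sum of these terms is at most $CK\sqrt{\av\cX\av\cN}$ in modulus.

An exceptional term $M=\ell_b\phi_cj_c$ satisfies $M=x_vMz_v$. It reverses the parity of $b$, so $M=x_bM+Mx_b$. Therefore $|\av M|\le C\|x_bY\|\,\|q_vY\|$. Here $b$ determines $c$ and $v$, and each $v$ arises from $K^2$ sites $b$. These terms too sum to at most $CK\sqrt{\av\cX\av\cN}$. This proves \eqref{eq:12}.

\step{7}{Proof of \eqref{eq:R}.}
This is the step which shows that resonances are present for every potential. In \eqref{eq:E} put $\zeta_c=u\sum_{w\in S_c'}X_w$. Let $\chi_c$ be the spectral projection onto $|\zeta_c|\le y_0$, with $y_0$ to be chosen.

We first show that $\chi_c$ excludes little. Write $\zeta_c=b_c+b_c^*+\kappa\mu_c$, where
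\[
b_c=u\sum_{w\in S_c'}d_w,\qquad \mu_c=u\sum_{w\in S_c'}(z_w+\tfrac12x_w).
\]
By \eqref{eq:field}, $\zeta_c^2\le4+8b_c^*b_c+2\kappa^2\mu_c^2$. Since $S_c'\subset B_{c^-}$, the bounds \eqref{eq:geom} and \eqref{eq:field} give
\[
\sum_c\av{b_c^*b_c+\mu_c^2}\ \le\ 2K\|uJ\|^2\av\cN\ \le\ CK\av\cN .
\]
All these operators commute with $p_c$. Moreover $z_{c^-}-q_c\le p_c\le z_{c^-}$ and $1-\chi_c\le\zeta_c^2/y_0^2$. Hence
\begin{equation}\label{eq:chi}
\frac1K\sum_cp_c\chi_c\ \ge\ \cN-\cX-\Big(\frac1K+\frac C{y_0^2}\Big)\cN\ \ge\ \frac12\,\cN-\cX ,
\end{equation}
once $y_0$ is fixed large enough, depending only on $r$ and $\rho$.

Next let $\Pi_c=\prod_{w\in S_c}o_w$. For real $y$ put $f=\phi\big(y-u\sum_{w\in S_c}X_w\big)$. On functions of the occupation numbers, $X_w$ acts as multiplication by $\nu_w$. Therefore
\[
\Pi_cf\,\Pi_c=\bar f\,\Pi_c,\qquad
\bar f=\omega\Big(\phi\Big(y-u\sum_{w\in S_c}\nu_w\Big)\Big).
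\]
Under $\omega$ the variable $u\sum_{S_c}\nu_w$ is a standardized binomial with $D$ trials. Its lattice spacing $u/\sigma$ is smaller than $\delta$, and $D$ is large, by \eqref{eq:par}. Since $\phi\ge\frac12$ on $[-\delta,\delta]$, the de Moivre--Laplace local limit theorem gives
\[
\bar f\ \ge\ 2c_2\delta\qquad\text{for }|y|\le y_0+1/\sigma ,
\]
where we may take $c_2\le1$.

As $0\le f\le1$, every vector $\Phi$ satisfies $\|f^{1/2}\Pi_c\Phi\|\le\|f^{1/2}\Phi\|+\|(1-\Pi_c)\Phi\|$. This implies $\bar f\le2f+3(1-\Pi_c)$. We apply it on each eigenspace of $\zeta_c$, with $y=h_{c^-}-h_c+\zeta_c$. That is allowed because $S_c$ and $S_c'$ are disjoint. The result is
\[
\phi_c\ \ge\ c_2\delta\,\chi_c-2\sum_{w\in S_c}q_w .
\]
Multiply by $p_c/K$, sum over $c$, and use \eqref{eq:chi}. Since the sets $S_c$ are disjoint, this gives \eqref{eq:R} with $c_1=c_2/2$.

\step{8}{Conclusion.}
Let $\beta=a\theta/\delta^2$ with $a\in(0,1)$, so that $\beta\le\eta$ by \eqref{eq:par}. Add \eqref{eq:01}, \eqref{eq:11}, and $\beta$ times \eqref{eq:02} and \eqref{eq:12}. The square roots are bounded by
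\begin{align*}
C\theta\sqrt{\av\cX\av\cN}&\ \le\ \tfrac14\av\cX+C'\theta^2\av\cN,\\
C\beta\Big(\delta+\frac\theta\delta\Big)\sqrt{\av\cX\av\cR}&\ \le\ \beta\theta\av\cR+C'\Big(\frac{\beta\delta^2}\theta+\frac{\beta\theta}{\delta^2}\Big)\av\cX ,
\end{align*}
where $C'$ also depends only on $r$ and $\rho$. The last bracket is at most $a+\eta^2$. A term $\beta\theta\av\cR$ is left over, and to it we apply \eqref{eq:R}. This yields
\[
i[L,A]\ \ge\ \Big(\frac34-C(a+\eta)\Big)\cX+\frac{\theta^2}\delta\Big(ac_1-\frac{6a}{K\delta}-\frac{C\delta u^2}{\theta^2}-C\delta\Big)\cN .
\]
By \eqref{eq:par} the second bracket is at least $ac_1-C\eta$. We choose first $a$ and then $\eta$ small, depending only on $r$ and $\rho$. Then \eqref{eq:mourre} holds with $g=ac_1\theta^2/(2\delta)$. \qed

\section{Discussion}

The two ingredients emphasized in \cite{AW1}, fluctuations and exponential growth, both appear in the proof. Fluctuations enter in Step 7. There the occupation numbers of $K^r$ sites bring a bond into resonance with probability of order $\delta$, whatever its bare detuning. Exponential growth enters through \eqref{eq:geom}, and through the fact that a site has $K$ children but only one parent. The boundary of an observable is therefore never small compared with its size, so the gain at the boundary outweighs the errors in the bulk. This fails on $\mathbb Z^d$, about which we make no claim.

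Fermi statistics was used only to identify the case $U=0$ with the one-particle problem. Theorems~\ref{thm:crit} and~\ref{thm:main} and Corollary~\ref{cor:therm} hold, with the same proofs, for hard-core bosons, i.e.\ for the XXZ model in an arbitrary bounded longitudinal field.

The results are limited to infinite temperature and to large $K$. For nearest-neighbor interactions Corollary~\ref{cor:main} needs $|U|\gg|t|$, although $|U|\ll W$. The exponent $7/6$ is the limit of our estimates and should not be read as the location of a transition. For random potentials the avalanche argument of \cite{DH} suggests that on a tree an interaction destroys localization at every strength of the disorder. A proof of this would presumably have to use the randomness, which ours does not.

The feedback used here, in which moving particles shift the energies of other bonds and so create new resonances, is related to what is known in the physics literature as spectral diffusion \cite{GMPB}. It would be of interest to know whether \eqref{eq:mourre} has a counterpart for Gibbs states at finite temperature, where it would bear on the existence of many-body mobility edges.

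\end{document}
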